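\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newenvironment{proof}[1][Proof]{\noindent {\sc #1:}}{$\Box$ \vspace{2 ex}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}

\begin{document}

\begin{center}
String-theoretic Euler characteristics and $K$-equivalences\\
that do not factor into flops
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The string-theoretic Euler characteristic is invariant under $K$-equivalence.
Kawamata's factorization conjecture would explain this by breaking every
$K$-equivalence into flops. We disprove the conjecture. In each dimension
$n\geq 5$ we construct two non-isomorphic $K$-equivalent smooth projective
varieties, neither of which admits any flop, even in the category of algebraic
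spaces. Their derived categories are nevertheless equivalent. The conjecture
also fails for smooth projective toric varieties of dimension six.
\end{abstract}

\section{Introduction}

Suppose that a finite group $G$ acts on a compact complex manifold $M$. Bryan
and Fulman \cite{BF} studied the averages
$$
\chi_m(M,G)=\frac{1}{|G|}\sum \chi(M^{g_1}\cap\cdots\cap M^{g_m})
$$
over commuting $m$-tuples in $G$, and evaluated them for symmetric products.
The model for this sequence is its second term, the string-theoretic Euler
characteristic. Atiyah and Segal \cite{AS} identified that term with the Euler
characteristic of equivariant $K$-theory. Hirzebruch and H\"ofer \cite{HH} found
in examples that it is also the Euler characteristic of a crepant resolution of
$M/G$.

The general form of the last observation concerns birational maps. A birational
map $X\dashrightarrow Y$ of smooth projective varieties or orbifolds is a
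{\em $K$-equivalence} if
$$
p^*K_X=q^*K_Y
$$
on a common resolution $X\stackrel{p}{\leftarrow}V\stackrel{q}{\rightarrow}Y$.
By work of Batyrev \cite{Bat}, Denef--Loeser \cite{DL} and Yasuda \cite{Yas},
such a map preserves the string-theoretic Euler characteristic. These proofs
compare two integrals, and do not say how $X$ is transformed into $Y$.

The expected geometric explanation consists of two conjectures. The first says
that every $K$-equivalence of smooth projective varieties is a composite of flops
(Kawamata \cite[Conjecture 3.6]{K17}; see also Wang \cite{Wang}). The second,
due to Bondal--Orlov \cite{BO2} and Kawamata \cite{K02}, says that
$K$-equivalent varieties have equivalent derived categories. The usual approach
to the second is to assume the first and treat one flop at a time. The first
conjecture is known in dimension three \cite{K02} and when $K_X$ is nef
\cite{K08}. N.~Zhang and S.~Zhang \cite{ZZ} recently disproved the variant of
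the second in which $p^*K_X=q^*K_Y$ is replaced by an inequality; their examples
are not $K$-equivalences.

The main result of this note (Theorem \ref{main}) is that the first conjecture
is false in every dimension at least five. It fails at the first step: our
varieties have no flopping contraction at all. Thus the relation under which the
string-theoretic Euler characteristic is invariant is not generated by crepant
morphisms. The same construction gives toric examples (Theorem \ref{toric}).
These contradict the toric case of the conjecture, which is stated as a theorem
in \cite[Theorem 3.7(2)]{K17} (see also \cite{K16}).

Finally, we note two things that are not settled here. We do not know whether
the factorization conjecture holds in dimension four. Nor do we decide the
conjecture on derived categories. We prove it for the pairs of Theorem
\ref{main}, where it cannot be obtained from a chain of flops between the two
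varieties.

\section{Examples}

We work over $\C$. A {\em crepant contraction} of a smooth projective variety
$X$ is a birational morphism $X\to W$ onto a normal proper algebraic space,
other than an isomorphism, such that $K_X\cdot C=0$ for every contracted curve
$C$.

\begin{theorem}\label{main}
For every $n\geq 5$ there are smooth projective $n$-folds $X$ and $Y$ of general
type and a $K$-equivalence $\varphi:X\dashrightarrow Y$ such that
\begin{enumerate}
\item neither $X$ nor $Y$ has a crepant contraction;
\item $X$ and $Y$ are not isomorphic;
\item $D^b(X)\cong D^b(Y)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{toric}
There is a toric $K$-equivalence, not an isomorphism, between two smooth
projective toric sixfolds which have no crepant contractions.
\end{theorem}

{\bf Remarks:} Every flop begins with a crepant contraction. So by parts 1 and
2, no chain of flops joins $X$ to $Y$, even if non-projective flops or flops of
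higher Picard rank are allowed.

The proof starts from a toric fivefold, described in Lemma \ref{model}. It
contains a family of flopping curves whose class $f$ breaks in one fiber as
\begin{equation}\label{relation}
f=2s+g_1+g_2 .
\end{equation}
Each of $s,g_1,g_2$ also moves away from that fiber. There we can make a blow-up
which preserves the $K$-equivalence (Lemma \ref{blowup}) but breaks the curve
into pieces of nonzero canonical degree. After this, none of the four classes
can be contracted crepantly (Lemma \ref{rigid}). The use of degenerating curves
to obstruct a morphism is in the spirit of Hironaka's non-projective threefolds.
Part 3 is proved last, with a tilting bundle (Lemma \ref{tilting}).

\medskip

Let $T=(\C^*)^3$ act on $\C^8$ with the weights in the first three rows of the
table below. We use $s,g_1,g_2$ both for the coordinates of a character and for
the corresponding one-parameter subgroups. The last row is defined by
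(\ref{relation}).
$$
\begin{array}{c|rrrrrrrr}
 & a_1&a_2&b_1&b_2&c_1&c_2&z_1&z_2\\ \hline
s  &-1&-1&0&0& 1& 1& 0& 0\\
g_1& 1& 0&1&0&-2& 0& 1&-1\\
g_2& 0& 1&0&1& 0&-2&-1& 1\\ \hline
f  &-1&-1&1&1& 0& 0& 0& 0
\end{array}
$$
The table has two symmetries. One exchanges the indices $1$ and $2$. The other
exchanges $a$ and $b$; it fixes $g_1,g_2$ and replaces $f$ by $-f$.

Let $S$ be the affine quotient and $o\in S$ the image of the origin. Let $X_0$
be the GIT quotient for a character with $s,g_1,g_2>0$, and let $Y_0$ be the
quotient obtained by exchanging $a$ and $b$ in the stability condition. The
identity of $\C^8$ induces a birational map $X_0\dashrightarrow Y_0$ over $S$.
We will use the invariant functions
$$
t_0=z_1z_2,\qquad t_1=a_2b_2c_2,\qquad t_2=a_1b_1c_1 .
$$
By a {\em standard flop} we mean the flop of a smooth $\PP^1$-bundle which, near
each fiber, is analytically the Atiyah flop times a polydisc.

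\begin{lemma}\label{model}
The varieties $X_0$ and $Y_0$ are smooth fivefolds with trivial canonical
bundle, projective over $S$ and isomorphic in codimension one. There are three
lines $\ell_0,\ell_1,\ell_2\subset S$ through $o$, with coordinates
$t_0,t_1,t_2$, outside which both are isomorphic to $S$. Moreover:
\begin{enumerate}
\item For $i=1,2$, over $t_i\neq0$ the map $X_0\dashrightarrow Y_0$ is an
isomorphism. The fibers over $\ell_i-o$ are planes $\PP^2$.
\item Over $t_0\neq 0$, the fibers of $X_0$ over $\ell_0-o$ are quadrics
$\PP^1\times\PP^1$, and $X_0\dashrightarrow Y_0$ is the standard flop of one of
the two rulings. Call the curves of this ruling $f$-curves and those of the
other $s$-curves.
\item The fiber $F$ of $X_0$ over $o$ is the union of two planes and two
Hirzebruch surfaces $\mathbf{F}_2$. Each plane deforms to the planes over one of
$\ell_1,\ell_2$. The fibers of each $\mathbf{F}_2$ deform to $s$-curves, and its
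negative section is a line in one of the planes.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega$ be a character with $s,g_1,g_2>0$. A minimal set of weights whose
cone contains $\omega$ has at most three elements. By the signs in the table it
contains one of $c_1,c_2$, one of $a_1,b_1,z_1$ and one of $a_2,b_2,z_2$.
Solving for the coefficients in the nine cases which remain up to symmetry, we
find that the minimal sets are
$$
\{c_k,b_1,b_2\},\ \{c_k,b_1,z_2\},\ \{c_k,b_2,z_1\}\ \ (k=1,2),\qquad
\{c_2,a_1,b_2\},\ \{c_1,a_2,b_1\},
$$
independently of $\omega$. Each is a basis of the character lattice. Hence $T$
acts freely on the semistable locus, $X_0$ is smooth, and every such $\omega$
is ample on $X_0$. The unstable locus is the union of the zero sets of
\begin{equation}\label{unstable}
\{b_1,b_2\},\quad \{c_1,c_2\},\quad \{a_i,b_i,z_i\},\quad \{c_j,b_i,z_i\},
\qquad \{i,j\}=\{1,2\}.
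\end{equation}
It has codimension two, so $X_0$ and $Y_0$ agree in codimension one. The weights
add up to zero, so the canonical bundle is trivial.

A complete curve in $X_0$ has class $\alpha s+\gamma_1g_1+\gamma_2g_2\neq 0$
with $\alpha,\gamma_1,\gamma_2\geq0$, and any coordinate of negative degree
vanishes on it. If $\alpha>\gamma_1,\gamma_2$, then the curve lies in
$E=\{a_1=a_2=0\}$. Otherwise we may assume that $\gamma_1\geq\alpha,\gamma_2$.
Then $c_1$ vanishes. If $\gamma_1=\gamma_2$ then $c_2$ vanishes too, which
(\ref{unstable}) forbids. So $\gamma_1>\gamma_2$ and $z_2$ vanishes. Thus every
complete curve lies in $E$, in $D_1=\{c_1=z_2=0\}$ or in $D_2=\{c_2=z_1=0\}$.
The invariant monomials which do not vanish identically on these three
subvarieties are the powers of $t_0$, $t_1$ and $t_2$ respectively. So their
images are three lines $\ell_0,\ell_1,\ell_2$, and $X_0\to S$ is an isomorphism
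elsewhere. The same lines arise for $Y_0$.

Where $t_1\neq0$, a point is stable exactly when $(a_1,b_1,z_1)\neq 0$. This
condition is symmetric in $a$ and $b$. On $D_1$ we have $b_2,c_2\neq0$, and
setting $b_2=c_2=1$ identifies $D_1$ with $\C\times\PP^2$, with coordinates
$a_2$ and $(a_1:b_1:z_1)$. The same holds for $D_2$. This proves part 1.

Where $t_0\neq 0$, set $z_1=1$. The remaining torus is generated by $s$ and $f$.
Stability means $b\neq0$, $c\neq 0$ for $X_0$, and $a\neq0$, $c\neq0$ for $Y_0$.
On a chart $c_k=1$ only $f$ acts, with weights $(-1,-1,1,1)$ on
$(a_1,a_2,b_1,b_2)$ and trivially on the other two coordinates. This is the
Atiyah flop times a surface, which proves part 2.

On $E$, stability means that $c\neq 0$ and one of $b_1b_2$, $b_1z_2$, $b_2z_1$
is nonzero. So $E$ is a $\PP^1$-bundle over a connected surface, with fiber
coordinates $(c_1:c_2)$, and its fibers over $t_0\neq0$ are the $s$-curves. The
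locus $t_0=0$ in $E$ has the two components $z_1=0$ and $z_2=0$. On the first we
may set $b_1=1$. This leaves $b_2,z_2,c_1,c_2$ with $(s,g_2)$-weights
$(0,1),(0,1),(1,0),(1,-2)$, which define $\mathbf{F}_2$. Its negative section
$c_2=0$ is a line in the plane $D_2\cap\{a_1=0\}$. The second component is
symmetric.
\end{proof}

Next we pass to projective varieties. Let
$X'\stackrel{\pi}{\rightarrow}Z\leftarrow Y'$ be birational morphisms of
projective $n$-folds which, analytically locally on $Z$, are isomorphic to open
pieces of $(X_0\to S\leftarrow Y_0)\times\C^{n-5}$. Then $X'$ and $Y'$ are
smooth and crepant over $Z$. Let $Z_p$, $Z_q$ and $Z_o$ be the smooth locally
closed subsets of $Z$ over which the fiber of $X'$ is a plane, a quadric and $F$
respectively. Call the diagram {\em admissible} if $Z_o$ is nonempty and meets
the closure of every connected component of $Z_q$.

Given an admissible diagram, choose the following centers.
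\begin{itemize}
\item Over each connected component of $Z_p$, one point of $X'$, and the
corresponding point of $Y'$.
\item Over each connected component of $Z_q$, one $f$-curve of $X'$, and the
curve of $Y'$ into which it is flopped.
\item Optionally, one point over the smooth locus of $Z$.
\end{itemize}
Let $X$ and $Y$ be the blow-ups of $X'$ and $Y'$ in these centers, and let
$\varphi:X\dashrightarrow Y$ be the induced map. A curve will be called
{\em vertical} if it maps to a point of $Z$.

\begin{lemma}\label{blowup}
The map $\varphi$ is a $K$-equivalence and is not an isomorphism. Over $Z-Z_o$
it is a standard flop. A vertical curve in $X$ of canonical degree zero is either
disjoint from all the exceptional divisors of $X\to X'$, or is one of the curves
of this flop.
\end{lemma}

\begin{proof}
Near a point center, $X'$ and $Y'$ are identified. Near a chosen $f$-curve we
have Atiyah coordinates $a,b$ and polydisc coordinates $u=(u_1,\ldots,u_{n-3})$.
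The centers are $a=u=0$ in $X'$ and $b=u=0$ in $Y'$.

Both blow-ups are quotients of open sets in the space of $(a',b',u',e)$ by one
two-dimensional torus. Its first factor acts on $(a',b')$ with weights $(-1,1)$,
and its second acts on $(a',u',e)$ with weights $(1,1,-1)$. In both cases
$u=eu'$ and $a_ib_j=ea'_ib'_j$. For $X$ the open set is $b'\neq0$,
$(a',u')\neq0$. For $Y$ it is $a'\neq0$, $(b',u')\neq 0$. The two conditions
agree where $u'=0$. Where $u'\neq0$ we get the Atiyah flop times the blown-up
polydisc.

So $\varphi$ is a standard flop over $Z-Z_o$. Near $Z_o$ both varieties are
crepant over $Z$. Hence $\varphi$ is a $K$-equivalence.

The exceptional divisors $G_j$ are disjoint. On vertical curves $K_X$ agrees
with $\sum k_jG_j$, where $k_j$ is $n-1$ or $n-2$. A vertical curve which meets
some $G_j$ without lying in it therefore has positive canonical degree. A curve
in the divisor over a point center has negative degree. On the divisor over an
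$f$-curve, $\OO(-G_j)$ is generated by the sections $a'_ib'_k$ and $u'_l$. The
curves on which it has degree zero are those along which these sections have
constant ratios. They are the curves $a'=0$, $[u']=\mathrm{const}$, which are
flopping curves.
\end{proof}

Lemma \ref{rigid} is the heart of the construction. Its proof uses the usual
rigidity principle. Let $h$ be a holomorphic map to a Hausdorff complex space. If
$h$ contracts a connected compact curve, then it contracts all nearby ones, since
they map into a Stein open set. By continuity, $h$ also contracts any limit of
contracted curves. So $h$ contracts either all or none of the members of a
connected family of connected curves.

\begin{lemma}\label{rigid}
Let $h:X\to W$ be a holomorphic map to a Hausdorff complex space. Suppose that
every vertical curve contracted by $h$ has canonical degree zero. Then $h$
contracts no vertical curve. The same holds for $Y$.
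\end{lemma}

\begin{proof}
Let $N\subset Z$ be the set of points over which some vertical curve is
contracted. It is closed, by semicontinuity of fiber dimension for the proper
map $X\to W\times Z$. By Lemma \ref{blowup} it lies in $Z_p\cup Z_q\cup Z_o$.

The set $N\cap Z_p$ is open in $Z_p$, and $N\cap Z_q$ is open in $Z_q$. Indeed,
a contracted curve which misses the exceptional divisors moves to all nearby
fibers, because $X'$ is locally a product along the stratum. The only other
possibility is a flopping curve. In that case all the flopping curves over the
same component of $Z_q$ are contracted.

{\em The set $N$ misses $Z_p$.} Otherwise a curve in a plane containing no
center is contracted, and then so are the lines of that plane. By rigidity, so
are the lines in all the planes over the same component of $Z_p$, apart from the
plane containing the center. Passing to the limit, $h$ contracts the strict
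transform of a line through the center. This curve has canonical degree $n-1$, a
contradiction.

{\em No $s$-curve in a quadric without a center is contracted.} Otherwise the
same argument shows that $h$ contracts the strict transform of an $s$-curve
meeting the blown-up $f$-curve. This has canonical degree $n-2$.

{\em The set $N$ misses $Z_o$.} Suppose that an irreducible curve in a component
of $F$ is contracted. Every curve on $\PP^2$, and every irreducible curve on
$\mathbf{F}_2$ other than a fiber or the negative section, moves and has
positive self-intersection. Contracting such a curve contracts the whole
surface. So in every case $h$ contracts a fiber of an $\mathbf{F}_2$ or a line
in one of the two planes. By part 3 of Lemma \ref{model}, this curve deforms to
an $s$-curve over $Z_q$ or to a line over $Z_p$. Both have just been excluded.

Finally, if $N$ met $Z_q$, it would contain a connected component of $Z_q$, and
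hence its closure. That closure meets $Z_o$. So $N$ is empty. The statement for
$Y$ follows by exchanging $a$ and $b$.
\end{proof}

It remains to find admissible diagrams. Let $\C^*$ act on $\C^8$ with weight one
on $a_1,a_2,z_1$ and weight zero on the other coordinates. It acts on $X_0$,
$Y_0$ and $S$. An invariant monomial not involving $a_1,a_2$ is a power of
$t_0$, so this is a positive grading of $\C[S]$. The functions $t_0,t_1,t_2$
have degree one, and the volume form has degree three.

\medskip

\begin{proof}[Proof of Theorem \ref{main}, parts 1 and 2]
Choose $d$ with $5d>n+4$ for which there are homogeneous
$\theta_1,\ldots,\theta_5\in\C[S]$ of degree $d$ defining a finite map
$S\to\C^5$. Let
$$
\mathcal{S}=\bigl(S\times(\C^{n+1}-0)\bigr)/\C^*,
$$
a bundle over $\PP^n$ with fiber $S$. Define bundles $\mathcal{X}$ and
$\mathcal{Y}$ with fibers $X_0$ and $Y_0$ in the same way. Take general forms
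$\sigma_1,\ldots,\sigma_5$ of degree $d$ on $\PP^n$. Let $Z\subset\mathcal{S}$
be given by $\theta_i=\sigma_i$ for $1\leq i\leq 5$, and let
$X'\subset\mathcal{X}$ and $Y'\subset\mathcal{Y}$ be its preimages. The map
$Z\to\PP^n$ is finite, so all three are projective.

The values of the $\sigma_i$ at any point can be varied freely. By generic
smoothness, $Z$ is therefore transverse to each of the finitely many subbundles
of $\mathcal{S}$ given by the orbits of the toric variety $S$. Along such a
subbundle, the diagram $\mathcal{X}\to\mathcal{S}\leftarrow\mathcal{Y}$ is
locally the product of a transverse slice with a polydisc. By the implicit
function theorem the five equations can be solved for five of the polydisc
coordinates. So $X'\to Z\leftarrow Y'$ has the required local form, and in
particular $Z$ is normal.

Each component of $Z$ maps onto $\PP^n$. There is just one point of $Z$ over
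each point of the nonempty set $\sigma_1=\cdots=\sigma_5=0$, so $Z$ is
connected. These points form $Z_o$. The closure of a component of $Z_q$ is
projective of dimension $n-4\geq1$. On it $t_0$ is a section of the ample bundle
$\OO(1)$, so $t_0$ vanishes somewhere, that is, the closure meets $Z_o$. Hence
the diagram is admissible.

By adjunction $K_Z=\OO(5d-n-4)$, which is ample. Thus $Z$ is a canonical model
and $\mathrm{Aut}(Z)$ is finite. Form $X$ and $Y$ as above, taking for the
optional center a smooth point $z\in Z$ with trivial stabilizer in
$\mathrm{Aut}(Z)$.

The divisor $K_X$ is the pull-back of $K_Z$ plus $\sum k_jG_j$. So $X$ is of
general type with canonical model $Z$, and every non-vertical curve has positive
canonical degree. A crepant contraction would therefore contract a vertical
curve, contradicting Lemma \ref{rigid}. The same applies to $Y$. This proves
part 1.

An isomorphism $X\to Y$ would induce an automorphism of $Z$. The point $z$ is the
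only smooth point of $Z$ whose fiber in $X$ or $Y$ has positive dimension, since
$X'\to Z$ and $Y'\to Z$ are small. So the automorphism fixes $z$ and is the
identity. The isomorphism would then be $\varphi$, contradicting Lemma
\ref{blowup}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{toric}]
Let $\overline{S}=\mathrm{Proj}\,\C[S][u]$ with $\deg u=1$. Let $\overline{X}$
be the quotient of $(X_0\times\C)-(F\times 0)$ by $\C^*$, and define
$\overline{Y}$ likewise. These are toric varieties, projective over
$\overline{S}$, and isomorphic to it away from the closures of the three lines.

Since $t_i$ has degree one, the part of $\overline{X}$ where $t_i\neq0$ is
$\{t_i=1\}\times\C$, while the corresponding part of $X_0$ is
$\{t_i=1\}\times\C^*$. The same holds for $\overline{Y}$. So the diagram has the
required local form along the three closed lines. The other singularities of
$\overline{S}$ form a closed set disjoint from these lines. Resolve them by a
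projective toric blow-up $Z\to\overline{S}$, and make the same blow-up of
$\overline{X}$ and $\overline{Y}$. The result is an admissible toric diagram
with $n=5$. Choose torus-invariant centers in the three fibers at infinity, and
form $X$ and $Y$.

Let $A$ be ample on $Z$. Let $P_X$ and $P_Y$ be the bundles
$\PP(\OO\oplus\OO(mA))$ over $X$ and $Y$. They are smooth projective toric
sixfolds. By Lemma \ref{blowup}, $P_X\dashrightarrow P_Y$ is a $K$-equivalence
and is not an isomorphism.

Suppose that $P_X$ has a crepant contraction. By rigidity, the torus translates
of a contracted curve and their limits are contracted. So some invariant curve
$C$ is contracted. The fibers of $P_X\to X$ have canonical degree $-2$, so $C$
lies in one of the two invariant sections. For curves in these sections,
$$
K_{P_X}\cdot C=K_X\cdot C\pm mA\cdot C .
$$
There are only finitely many invariant curves in $X$. So if $m$ is large, then
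$A\cdot C=0$ and $C$ is vertical. The formula also shows that every contracted
vertical curve in that section has degree zero on $K_X$. This contradicts Lemma
\ref{rigid}. The same argument applies to $P_Y$.
\end{proof}

We turn to derived categories. The method is Van den Bergh's \cite{VdB}: find
tilting bundles on the two sides with the same endomorphism algebra. As in
\cite{SVdB}, they are sums of line bundles whose characters lie in a polytope.
The additional requirement here is that $f$ take only the values $0$ and $-1$ on
these characters. This is what lets the equivalence pass through the blow-ups.

A character of $T$ is a triple $(f,g_1,g_2)$ with $f\equiv g_1+g_2 \pmod 2$. Call
$g=(g_1,g_2)\in\mathbf{Z}^2$ even or odd according to the parity of $g_1+g_2$.
Let $L_g$ be the line bundle of the character $(0,g)$ if $g$ is even, and of
$(-1,g)$ if $g$ is odd.

\begin{lemma}\label{tilting}
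Let $\TT$ be the sum of the eight bundles $L_g$ with $g\in\{0,1,2\}^2$ and
$g\neq(2,2)$. On both $X_0$ and $Y_0$, the bundle $\TT$ generates the derived
category and has no higher self-extensions. Its two endomorphism algebras are
equal.
\end{lemma}

\begin{proof}
The last statement holds because $X_0$ and $Y_0$ agree in codimension one.

The characters $\chi$ occurring in $\TT^\vee\otimes\TT$ satisfy
\begin{equation}\label{range}
|f|\leq1,\qquad |g_1|\leq 2,\qquad |g_2|\leq2,\qquad |g_1+g_2|\leq3 .
\end{equation}
These conditions respect both symmetries of the table. So for the vanishing it
suffices to show that (\ref{range}) implies $H^k(X_0,\OO(\chi))=0$ for $k>0$.

By \cite[Theorem 9.1.3]{CLS}, this group is the sum, over the Laurent monomials
of weight $\chi$, of the groups $\widetilde{H}^{k-1}(\Delta_J)$. Here $J$ is the
set of variables with negative exponent, and $\Delta_J$ is the simplicial complex
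on $J$ whose minimal non-faces are the sets (\ref{unstable}) contained in $J$.
Only nonempty $J$ contribute. If $J$ is not a union of sets (\ref{unstable}),
then $\Delta_J$ is a cone and contributes nothing.

Suppose that a one-parameter subgroup $\lambda$ has weights $\geq0$ on $J$ and
$\leq0$ off $J$. Then $\lambda(\chi)\leq-\eta$, where $\eta$ is the sum of the
positive weights of $\lambda$. We have $\eta=2$ for $f$, $\eta=3$ for $\pm g_i$,
and $\eta=4$ for $\pm(g_1+g_2)$. So any of these choices of $\lambda$
contradicts (\ref{range}). Up to exchanging the indices, they dispose of the
following unions $J$.
$$
\begin{array}{l|c}
\qquad J&\lambda\\ \hline
a_1,a_2\notin J;\ \ b_1,b_2\in J & f\\
a_1,a_2,b_1,b_2\notin J & -g_1-g_2\\
a_1,a_2,b_2\notin J;\ \ b_1\in J & -g_2\\
a_1\in J;\ \ c_1,z_2\notin J & g_1\\
a_1,c_1\in J;\ \ b_2\notin J & -g_2\\
a_1,z_2\in J;\ \ c_1,c_2\notin J & g_1+g_2
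\end{array}
$$
Every remaining union contains $\{a_1,b_1,b_2,z_1\}$ together with either $c_1$
or both of $z_2,c_2$. Suppose that $\lambda=\alpha s+\gamma_1g_1+\gamma_2g_2$ is
nonnegative on such a $J$. The first four variables give $\gamma_1\geq\alpha$
and $\gamma_1\geq\gamma_2\geq 0$. In either case the others give
$\alpha\geq2\gamma_1$. So $\lambda=0$. Hence the weights in $J$ positively span
the character space, and there is an invariant monomial with support exactly
$J$. Its inverse exhibits $\widetilde{H}^{k-1}(\Delta_J)$ as a summand of
$H^k(X_0,\OO)$, which is zero because toric singularities are rational. This
proves the vanishing.

For generation on $X_0$, let $\Gamma$ be the set of $g$ such that $L_g$ lies in
the thick subcategory generated by $\TT$. The Koszul complex of $(b_1,b_2)$ is
exact, and it shows that the $L_g$ generate all the line bundles $\OO(\chi)$. So
it suffices to prove that $\Gamma=\mathbf{Z}^2$.

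By (\ref{unstable}), the Koszul complexes of
$$
(c_1,c_2),\qquad (b_2,z_2,a_2b_1),\qquad (b_1,z_1,c_2)
$$
are exact on $X_0$, as are those obtained by exchanging the indices. If the first
starts at any $L_g$, or the second or third starts at an $L_g$ with $g$ odd,
then all the summands are distinct bundles $L_{g'}$. If all but one of these
$g'$ lie in $\Gamma$, so does the remaining one.

The first complex gives $(2,2)\in\Gamma$, so $\Gamma$ contains the square
$Q=\{0,1,2\}^2$. The second complex, started at $(1,0)$, has all its terms in
$Q$ except $(1,3)$. The third, started at $(0,3)$, has all its other terms in
$Q\cup\{(1,3)\}$. The first then gives $(2,3)$. Exchanging the indices, and
using the first complex once more for $(3,3)$, we get
$\{0,1,2,3\}^2\subset\Gamma$.

The same argument applies to every even translate of $Q$. So if
$v+Q\subset\Gamma$ with $v$ even, then the same holds for $v+(1,0)$, $v+(0,1)$
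and $v+(1,1)$. For $w$ odd, the reflection $g\mapsto w-g$ permutes the sets of
terms of our complexes. So for $v$ odd we may subtract these three vectors
instead. Combining the two rules takes any $v$ to each of its four nearest
neighbors. Hence $\Gamma=\mathbf{Z}^2$.

On $Y_0$ the roles of $a$ and $b$ are exchanged. This only exchanges even and
odd in the argument.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part 3]
The bundle $\TT$ is $\C^*$-equivariant, so it descends to $\mathcal{X}$ and
$\mathcal{Y}$ and restricts to bundles $\TT_X$ on $X'$ and $\TT_Y$ on $Y'$. The
five equations of $Z$ form a regular sequence on each of $\mathcal{S}$,
$\mathcal{X}$ and $\mathcal{Y}$. By base change and Lemma \ref{tilting}, $\TT_X$
and $\TT_Y$ are tilting bundles locally over $Z$, with the same sheaf
$\mathcal{A}$ of endomorphism algebras. As in \cite[Section 3]{VdB}, they give
an equivalence
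$$
D^b(X')\cong D^b(Z,\mathcal{A})\cong D^b(Y')
$$
which is local over $Z$. Its kernel $\mathcal{E}$ is supported on
$X'\times_ZY'$.

We identify $\mathcal{E}$ over $Z-Z_o$. By tilting again, the functor
$\mathcal{G}\mapsto R(\pi\times1)_*(\mathcal{G}\otimes\TT_X)$ is an equivalence
from $D^b(X'\times Y')$ to the derived category of coherent
$\mathcal{A}$-modules on $Z\times Y'$. It takes $\mathcal{E}$ to the sheaf
$\TT_Y$, placed on the graph of $Y'\to Z$.

Over $Z-Z_o$ the map $X'\dashrightarrow Y'$ is a standard flop. Let $V$ be its
graph, with projections $p,q$ and exceptional divisor $B$. Since $f$ is $0$ or
$-1$ on each summand of $\TT$, the bundle $p^*L_g$ is either $q^*L_g$ or
$q^*L_g(B)$. As $q$ blows up a smooth center of codimension two,
$Rq_*p^*\TT_X=\TT_Y$. This isomorphism respects the action of $\mathcal{A}$,
because it does so on a dense open set. So $\OO_V$ and $\mathcal{E}$ have the
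same image under the functor above. Therefore $\mathcal{E}\cong\OO_V$ over
$Z-Z_o$.

Now cover $Z$ by $Z-Z_o$ and by the complement of the images of the centers. Over
the second open set, $X=X'$ and $Y=Y'$, and we use the kernel $\mathcal{E}$.
Over the first, $\varphi$ is a standard flop by Lemma \ref{blowup}, and we use
the structure sheaf of its graph. This defines an equivalence there, by the
theorem of Bondal and Orlov on standard flops (\cite{BO1}; see
\cite[Section 4]{BO2} for families). We have just seen that the two kernels
agree on the overlap. So they glue to an object of $D^b(X\times Y)$ supported on
$X\times_ZY$. Let $\Phi$ be the associated functor.

By \cite[Theorem 1.1]{Bri}, $\Phi$ is an equivalence provided that
\begin{enumerate}
\item $\mathrm{Hom}(\Phi\OO_x,\Phi\OO_{x'}[k])$ is $\C$ when $x=x'$ and $k=0$,
and vanishes unless $x=x'$ and $0\leq k\leq n$;
\item $\Phi\OO_x\otimes K_Y\cong\Phi\OO_x$ for all $x$.
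\end{enumerate}
If $x$ and $x'$ lie over different points of $Z$, then their images have
disjoint supports. Otherwise the first condition can be checked over one of the
two open sets, where $\Phi$ is an equivalence. For the second, $\Phi\OO_x$ is
supported on a point, on a flopping curve, or on a fiber of $Y'\to Z$ containing
no center. In each case $K_Y$ is trivial near the support. Hence
$D^b(X)\cong D^b(Y)$.
\end{proof}

\end{document}
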